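# Properties of the gradient squared of non-Gaussian gradient interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the gradient squared, and more generally smooth local functions of the gradient, of the interface model on $U_\varepsilon=U/\varepsilon\cap\mathbb Z^d$, $d\ge2$, with an even, uniformly convex $C^4$ potential. No closeness to the Gaussian case is assumed. We determine the scaling limit of all $k$-point correlation functions. For the gradient squared it equals, up to one constant factor per point, the limit found by Cipriani, Hazra, Rapoport and Ruszel for the discrete Gaussian free field. For the virial $\nabla\phi\cdot V'(\nabla\phi)$ it does not depend on the potential at all. Under a different rescaling both fields converge to a non-degenerate white noise in $\mathcal C^\alpha(\mathbb R^d)$, $\alpha<-d/2$. The results follow from a quantitative replacement of local observables by polynomials in the averaged slope.

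## 1 Introduction

The Gaussian free field (GFF) is expected to describe the large-scale behaviour of many random surfaces. A standard class in which to test this consists of the gradient interfaces, with formal Hamiltonian
$$H(\phi)=\sum_{x\in\mathbb Z^d}\sum_{i=1}^dV\big(\phi(x+e_i)-\phi(x)\big).$$
A quadratic $V$ gives the discrete Gaussian free field (DGFF). For uniformly convex $V$, *linear* statistics of $\phi$ converge to those of a GFF, by Naddaf and Spencer [23], Giacomin, Olla and Spohn [19] and, in planar domains, Miller [22]. Quantitative methods were developed in [4, 6], and classes of non-convex potentials are treated in [10].

Less is known about nonlinear observables. Cipriani, Hazra, Rapoport and Ruszel [11] considered the centered gradient squared
$$\Phi_\varepsilon(x)=|\nabla\phi(x)|^2-\mathbb E|\nabla\phi(x)|^2$$
of the DGFF on $U_\varepsilon$ with zero boundary conditions. They proved two limit theorems, both by means of Wick's formula. Here we prove both limit theorems for every potential satisfying
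$$V\in C^4(\mathbb R)\text{ is even},\qquad 0<c_-\le V''\le c_+,\qquad V''',\,V''''\text{ are bounded}.\tag{V}$$

### $k$-point correlation functions

Our first result (Theorem 1 and Corollary 1) states that, for distinct points $x^{(1)},\dots,x^{(k)}\in U$,
$$\lim_{\varepsilon\to0}\varepsilon^{-dk}\,\mathbb E\Big[\prod_{j=1}^k\Phi_\varepsilon\big(x^{(j)}_\varepsilon\big)\Big]=\lambda_V^k\;\mathcal K_U\big(x^{(1)},\dots,x^{(k)}\big).$$
Here $\mathcal K_U$ is the Gaussian limit of [11, Theorem 1], and the constant $\lambda_V$ is expressed through the infinite-volume Gibbs states. If $|\nabla\phi|^2$ is replaced by $\nabla\phi\cdot V'(\nabla\phi)$, the constant equals $1$ for every $V$.

Adame-Carrillo, Behzad and Kytölä [1] extended the Gaussian result to all polynomial local fields of the planar DGFF. For weak perturbations of the DGFF, renormalization group methods give asymptotics of correlations [18, 20]. Outside the perturbative regime, the best general bound on covariances of local observables known to us is of order $|x-y|^{-d}$ and comes from Delmotte and Deuschel [15]. It is not summable. For even observables we obtain the order $|x-y|^{-2d}$, which the virial shows to be sharp.

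### Scaling limit

Our second result (Theorem 2) is that $\varepsilon^{-d/2}\Phi_\varepsilon$ converges in law to $\sqrt\chi\,W$, where $W$ is white noise and $0<\chi<\infty$. The convergence holds up to the boundary of $U$, whereas in [11, Theorem 2] it is local. For a general observable the limit is the sum of a white noise and an independent derivative of the GFF.

Coppini and Ruszel proved white noise limits for nonlinear functions of stationary Gaussian lattice fields [13]. In [14] they treat non-Gaussian fields under hypotheses on the cumulants, which they verify in the Dobrushin uniqueness regime. The models considered here are neither Gaussian nor in that regime.

### Proof ideas

Both results follow from Theorem 3. Seen from distance $N$, an even observable can be replaced by a quadratic form in the slope averaged at scale $N$, with an error much smaller than $N^{-d}$.

To prove this we condition on noisy block averages of $\phi$ in a shell. This screens the boundary condition and leaves a smooth dependence on an external field. The field produces slopes of order $N^{-d/2}$, too small for a direct homogenization argument. We therefore amplify it until the slopes are of order $N^{-1/6}$, prove local equilibrium there, and return to the original size by Taylor's formula. The derivatives are controlled by an almost-Lipschitz estimate for the linearized Langevin dynamics.

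Several ideas come from earlier work. Coupling dynamics through a common noise is due to Funaki and Spohn [16], and tilted dynamics serve as correctors in Armstrong and Dario [4]. The regularity proof follows the compactness method of Avellaneda and Lin [7] and uses Nash's entropy [24]. Higher linearized equations are studied in [5]. Block spins and conditional expectations are renormalization group tools [18, 25], and the screening estimate is of Combes–Thomas type [12].

**Structure of the paper.** Section 2 introduces the model and Section 3 states the results. The proofs are in Section 4, except for the regularity estimate, which is proved in the Appendix. Section 5 lists open questions.

## 2 Notation and preliminaries

**Notation.** We write $\nabla_i\phi(x)=\phi(x+e_i)-\phi(x)$, $\nabla^*$ for the adjoint of $\nabla$, and $\Delta=-\nabla^*\nabla$. Derivatives of $V$ act on vectors componentwise. On the lattice, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_m$ refer to counting measure, while $\|\cdot\|_{L^m}$ is used for random variables. Boxes and cylinders are
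$$\Lambda_r(x)=\{y:|y-x|_\infty\le r\},\qquad \Lambda_r=\Lambda_r(0),\qquad Q_r(t,x)=(t-r^2,t]\times\Lambda_r(x).$$
An equation holds in $Q_r$ if it holds at the sites whose neighbours all lie in the box. A *coefficient field* is a measurable diagonal matrix $a(t,x)$ with entries in $[c_-,c_+]$. As in [11], $\Pi([k])$ is the set of partitions of $[k]=\{1,\dots,k\}$, and $S^0_{\rm cycl}(B)$ is the set of full cycles of $B$ without fixed points.

### 2.1 Functions of the interface and white noise

Throughout, (V) holds and $U\subset\mathbb R^d$, $d\ge2$, is a bounded Lipschitz domain. For finite $\Lambda\subset\mathbb Z^d$, let $\mu_\Lambda$ be the probability measure proportional to $e^{-H(\phi)}\prod_{x\in\Lambda}d\phi(x)$, where $\phi=0$ off $\Lambda$ and $H$ is summed over the edges meeting $\Lambda$. For $p\in\mathbb R^d$, let $\nu_p$ be the ergodic gradient Gibbs state of slope $p$ [16].

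**Definition 1.** An *observable* is a $C^3$ function $F$ of finitely many gradients $\nabla_i\phi(y)$ whose derivatives of order at most three grow at most polynomially. Its translate by $x$ is $F_x$, and $\bar F(p)=\nu_p(F_0)$. We set $n_F=2$ if $F$ is even under $\phi\to-\phi$, and $n_F=1$ if it is odd.

The main examples are the *gradient squared* $|\nabla\phi(0)|^2$ and the *virial* $\nabla\phi(0)\cdot V'(\nabla\phi(0))$. They coincide when $V(t)=t^2/2$. (The DGFF of [11] has $2d$ times the covariance of this one.)

Under $\mu_{U_\varepsilon}$, put $\Phi^F_\varepsilon(x)=F_x-\mathbb EF_x$ for $x\in U_\varepsilon$, and $\Phi_\varepsilon^F(x)=0$ otherwise. This field acts on test functions by
$$\langle\Phi^F_\varepsilon,f\rangle=\int_{\mathbb R^d}\Phi^F_\varepsilon(\lfloor x/\varepsilon\rfloor)f(x)\,dx .$$

Let $G_U$ be the continuum Dirichlet Green's function, $\overline\Gamma$ the GFF with covariance $G_U$, and $W$ white noise on $U$. Both $W$ and $\nabla\overline\Gamma$ act on $L^2(U)$. We view them as distributions on $\mathbb R^d$ by restricting test functions to $U$.

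### 2.2 Besov–Hölder spaces

For $\alpha<0$, the space $\mathcal C^\alpha(\mathbb R^d)$ is the completion of $C_c^\infty(\mathbb R^d)$ in the norm
$$\sup_{\lambda\in(0,1],\,x,\,\zeta}\lambda^{-\alpha-d}\Big|\int f(y)\,\zeta\big((y-x)/\lambda\big)\,dy\Big|,$$
where $\zeta$ is supported in the unit ball and $\|\zeta\|_{C^{-\lfloor\alpha\rfloor}}\le1$. See [17].

## 3 Main results

We first identify the constants that appear in the limits.

**Proposition 1.** *Let $F$ be an even or odd observable. There is a homogeneous polynomial $P_F$ of degree $n_F$, possibly zero, such that for every $\delta>0$*
$$\bar F(p)=\bar F(0)+P_F(p)+O(|p|^{3-\delta})\qquad(p\to0).$$
*There is $\bar a\in[c_-,c_+]$ with $\nu_p(V'(\nabla\phi(0)))=\bar a\,p+O(|p|^{3-\delta})$. For the gradient squared, $P_F(p)=b_V|p|^2$ for some $b_V\in\mathbb R$. For the virial, $P_F(p)=\bar a|p|^2$.*

**Theorem 1.** *Let $F^1,\dots,F^k$ be observables, each even or odd, and let $n=\sum_jn_{F^j}$. Let $x^{(1)},\dots,x^{(k)}\in U$ be distinct and $x^{(j)}_\varepsilon=\lfloor x^{(j)}/\varepsilon\rfloor$. Then*
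$$\lim_{\varepsilon\to0}\varepsilon^{-dn/2}\,\mathbb E\Big[\prod_{j=1}^k\Phi^{F^j}_\varepsilon\big(x^{(j)}_\varepsilon\big)\Big]=\mathbb E\Big[\prod_{j=1}^k:\!P_{F^j}\big(\bar a^{-1/2}\nabla\overline\Gamma(x^{(j)})\big)\!:\Big].$$
*The right-hand side denotes the sum over complete Feynman diagrams without self-contractions, with propagator $\bar a^{-1}\partial^{(1)}_i\partial^{(2)}_{i'}G_U(x^{(j)},x^{(j')})$.*

**Corollary 1.** *If $P_F(p)=b|p|^2$, then $\varepsilon^{-dk}\,\mathbb E\prod_j\Phi_\varepsilon^F(x^{(j)}_\varepsilon)$ converges to $(b/\bar a)^k\,\mathcal K_U$, where*
$$\mathcal K_U=\sum_{\varpi\in\Pi([k])}\prod_{B\in\varpi}2^{|B|-1}\sum_{\sigma\in S^0_{\rm cycl}(B)}\ \sum_{\iota:B\to[d]}\ \prod_{j\in B}\partial^{(1)}_{\iota(j)}\partial^{(2)}_{\iota(\sigma(j))}G_U\big(x^{(j)},x^{(\sigma(j))}\big).$$
*Thus $\lambda_V=b_V/\bar a$, and for the virial the limit is $\mathcal K_U$ for every $V$.*

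In $d=2$ these limits are conformally covariant with scale dimension $2$, because $\mathcal K_U$ is [11].

For an arbitrary observable $F$, define $v_F\in\mathbb R^d$ by writing the polynomial of its odd part as $p\mapsto v_F\cdot p$. Put $\tilde F=F-v_F\cdot\nabla\phi(0)$.

**Theorem 2.** *For every observable $F$, the series $\chi_F=\sum_{z\in\mathbb Z^d}\operatorname{Cov}_{\nu_0}(\tilde F_0,\tilde F_z)$ converges absolutely. For every $\alpha<-d/2$,*
$$\varepsilon^{-d/2}\,\Phi^F_\varepsilon\ \overset{d}\longrightarrow\ \sqrt{\chi_F}\,W+\bar a^{-1/2}\,v_F\cdot\nabla\overline\Gamma\qquad\text{in }\mathcal C^\alpha(\mathbb R^d),$$
*with $W$ and $\overline\Gamma$ independent. For the gradient squared and the virial, $v_F=0$ and $\chi_F>0$.*

### 3.1 Fock space structure

The limit in Theorem 1 is a correlation of Fock space fields. The next theorem is the corresponding statement on the lattice. Fix a smooth radial probability density $\rho$ supported in the unit ball, and set
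$$\rho_r=r^{-d}\rho(\cdot/r),\qquad u_N(x)=\sum_y\rho_N(y-x)\nabla\phi(y),\qquad\mathcal F_N(x)=\sigma\big(\phi(y):y\notin\Lambda_{8N}(x)\big).$$

**Theorem 3.** *Let $F$ be even or odd, $m<\infty$, and $Z=F_x-P_F(u_N(x))$. For all large $N$ and all finite $\Lambda\supset\Lambda_{8N}(x)$, under $\mu_\Lambda$,*
$$\big\|\mathbb E[Z\mid\mathcal F_N(x)]-\mathbb EZ\big\|_{L^m}\le C N^{-n_Fd/2-1/7},$$
*where $C$ does not depend on $N$, $x$ or $\Lambda$.*

## 4 Proofs

### 4.1 Previous results from literature

**(P1) Concentration** [9, 8, 2]. Let $\pi\propto e^{-\mathcal H}$ on a Euclidean space, with $\operatorname{Hess}\mathcal H\ge K$ for a constant positive definite matrix $K$. For $m\ge2$,
$$\|X-\pi(X)\|_{L^m}\le C\sqrt m\,\big\|\langle\partial X,K^{-1}\partial X\rangle^{1/2}\big\|_{L^m}.$$
If $K\ge c\nabla^*\nabla$ and $X$ is a function of $\nabla\phi$, the bracket is at most $c^{-1}\|DX\|_2^2$, where $D$ is the derivative in the gradient variables. In particular, under $\mu_\Lambda$, uniformly in $\Lambda$,
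$$\Big\|\sum_xf(x)(F_x-\mathbb EF_x)\Big\|_{L^m}\le C_m\|f\|_2,\qquad \|u_N(x)\|_{L^m}\le C_mN^{-d/2}.\tag{1}$$

**(P2) Nash's estimate** ([15, Section 4]; see also [19, Appendix B] and [3]). There are $\gamma\in(0,1)$ and $C$, depending only on $d,c_\pm$, such that for every coefficient field $a$, solutions of $\partial_tw+\nabla^*a\nabla w=0$ in $Q_r$ satisfy
$$\operatorname{osc}_{Q_{r'}}w\le C(r'/r)^\gamma\operatorname{osc}_{Q_r}w\qquad(1\le r'\le r).$$
If the equation has a right-hand side $f$, the maximum principle then gives
$$|\nabla w(t,x)|\le Cr^{-\gamma}\operatorname{osc}_{Q_r(t,x)}w+Cr^2\|f\|_\infty.\tag{2}$$
We also use Caccioppoli's inequality: for a solution in $Q_{2r}$, the mean of $|\nabla w|^2$ on $Q_r$ is at most $Cr^{-2}(\operatorname{osc}_{Q_{2r}}w)^2+Cr^2\|f\|_\infty^2$.

**(P3) Gibbs states** [16]. The state $\nu_p$ is the limit of the periodic gradient measures of slope $p$. It satisfies the DLR equations and has mean gradient $p$. It inherits the lattice symmetries, and (P1) for linear functions of $\nabla\phi$.

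**(P4) Tightness** ([17, Theorem 2.30], with regularity exponent $-d/2$). Suppose a family of random distributions satisfies $\|\langle X,f\rangle\|_{L^m}\le C_m\|f\|_{L^2}$ for all $m$ and $f$. Then it is tight in $\mathcal C^\alpha_{\rm loc}(\mathbb R^d)$ for every $\alpha<-d/2$.

### 4.2 Langevin dynamics on a torus

Let $N$ be large and set
$$\mathbb T=(\mathbb Z/20N\mathbb Z)^d,\qquad T=N^3,\qquad \ell=\lfloor N/\log^2N\rfloor .$$
We write $N^{-\infty}$ for a quantity that is $O(N^{-D})$ for every $D$. The notation $X\prec Y$ means $|X|\le N^{o(1)}Y$, outside an event of probability $N^{-\infty}$ if $X$ is random. Such bounds are uniform in all parameters. Every variable below has moments bounded by powers of $N$, so the exceptional events contribute $N^{-\infty}$ to expectations.

Call a symmetric operator $M\ge0$ on $\mathbb R^{\mathbb T}$ *admissible* if
$$\|M\|_{\infty\to\infty}\le\ell^{-2},\qquad\nabla^*\nabla+M\ge c_0N^{-2},$$
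where $c_0>0$ is a small constant depending on $d$. Translates of admissible operators are admissible. One example is $M_0=N^{-2}$.

For a second example, consider the blocks $\ell z+\{0,\dots,\ell-1\}^d$, $z\in\mathbb Z^d$, that lie in $\Lambda_{7N}\setminus\Lambda_{2N}$. Let $S$ be their union. Let $A$ replace a function by its average on each block and by zero off $S$, and put $M_1=\ell^{-2}A$. Poincaré's inequality on the blocks and on $\mathbb T$ gives
$$\ell^{-2}\|y\mathbf 1_S\|_2^2\le C\|\nabla y\|_2^2+\langle y,M_1y\rangle,\qquad\|y\|_2^2\le C\|y\mathbf 1_S\|_2^2+CN^2\|\nabla y\|_2^2.\tag{3}$$
Hence $M_1$ is admissible.

For admissible $M$, $|p|\le1$ and $\|f\|_\infty\le1$, let $\pi_{M,p,f}\propto e^{-\mathcal H}$, where
$$\mathcal H(\phi)=\sum_{x,i}V(\eta_i(x))+\tfrac12\langle\phi,M\phi\rangle-\langle f,\phi\rangle,\qquad\eta=p+\nabla\phi.$$
Observables are evaluated at $\eta$. We have $\operatorname{Hess}\mathcal H\ge c(\nabla^*\nabla+N^{-2})$. This measure is reversible for
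$$d\phi_t=\big(-\nabla^*V'(\eta_t)-M\phi_t+f\big)\,dt+\sqrt2\,dB_t.\tag{4}$$

All dynamics are driven by the same two-sided Brownian motions $B$. Two solutions of (4) approach each other in $\ell^2$ at rate $e^{-ct/N^2}$. Hence there is a unique stationary solution $\hat\phi^{M,p,f}$, and it is a function of the increments of $B$. Our reference objects are
$$\phi^0=\hat\phi^{M_0,0,0},\qquad a=V''(\nabla\phi^0).$$
We denote by $\phi^{M,p,f}$ the solution of (4) that equals $\phi^0$ at time $0$. On $[T/2,T]$ it is within $N^{-\infty}$ of $\hat\phi^{M,p,f}$ in every $L^m$.

**Lemma 1.** *Let $h=\pi_{M,p,f}(\phi)$. Then $\sup_{|t|\le4T}\|\hat\phi^{M,p,f}_t-h\|_\infty\prec1$.*

*If $M=M_0$ and $f=0$, then $h=0$. In this case put $\tau_N(p)=\pi_{M_0,p,0}(V'(\eta(0)))$. Simultaneously for all $|t|\le4T$ and all cubes $Q$, the average of $V'(\hat\eta_t)$ over $Q$ differs from $\tau_N(p)$ by $\prec|Q|^{-1/2}$. Moreover, for $0<q\le1$, $\tau_N(qe_i)=\mathsf a\,qe_i$ with $\mathsf a=\mathsf a(N,q)\in[c_-,c_+]$.*

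*Proof.* At a fixed time both bounds follow from (P1), since $(\nabla^*\nabla+N^{-2})^{-1}(x,x)\le C\log N$. Take a union bound over sites, cubes and a time grid of mesh $N^{-C}$. The drift is Lipschitz, so for large $C$ the increments between grid points are $\prec N^{-d}$.

If $M=M_0$ and $f=0$, the measure is translation invariant and $\sum_x\phi(x)$ is a centered Gaussian. Thus $h=0$. Lattice symmetries give $\tau_N(qe_i)=\mathsf a\,qe_i$.

Finally, $\tau_N=\nabla\sigma_N$ with $\sigma_N(p)=-|\mathbb T|^{-1}\log\int e^{-\mathcal H}$. Differentiation gives $D^2\sigma_N\le c_+$. Since $\sum_x\nabla\phi(x)=0$, the function $\mathcal H-\frac{c_-}2|\mathbb T||p|^2$ is jointly convex in $(\phi,p)$. Prékopa's theorem gives $D^2\sigma_N\ge c_-$. ∎

The difference of two dynamics with gradients $\eta,\eta'$ solves a linear equation with coefficient field
$$\tilde a=\int_0^1V''\big(\eta+u(\eta'-\eta)\big)\,du .$$
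We call a coefficient field $\tilde a$ *close* on a set if $|\tilde a-a|\le1/\log N$ there. Since $V'''$ is bounded, this holds whenever $\eta$ and $\eta'$ are within a negative power of $N$ of $\nabla\phi^0$.

**Proposition 2.** *There is an event $\mathcal G$ of probability $1-N^{-\infty}$, determined by $\phi^0$ and invariant under $\phi^0\to-\phi^0$, on which $\sup_{|t|\le T}\|\phi^0_t\|_\infty\le N^{o(1)}$ and the following holds. Let $1\le r\le N$, $0\le t\le T$, and let $\tilde a$ be close on $Q_r(t,x)$. If $\partial_tw+\nabla^*\tilde a\nabla w=\nabla^*g+f$ in $Q_r(t,x)$, then*
$$|\nabla w(t,x)|\le N^{o(1)}\big(r^{-1}\operatorname{osc}_{Q_r(t,x)}w+\|g\|_\infty+r\|f\|_\infty\big).$$

The proof is in the Appendix and uses only (P2) and Lemma 1.

**Lemma 2.** *Work on $\mathcal G$. Let $M$ be admissible, $t_*\le T$, and let $\tilde a$ be close on $[0,t_*]\times\mathbb T$. If $w(0)=0$ and $\partial_tw+\nabla^*\tilde a\nabla w+Mw=\nabla^*g+f$ on this set, then*
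$$\|\nabla w\|_\infty+N^{-1}\|w\|_\infty\le N^{o(1)}K,\qquad K=\|g\|_\infty+N\|f\|_\infty .$$

*Proof.* The energy estimate gives $\sup_t\|w_t\|_2\le CN^{1+d/2}K$. Fix a small $\delta>0$. Extend $w,g,f$ by zero, and $\tilde a$ by $a$, to negative times. Proposition 2 with $r=N$, treating $Mw$ as a source, gives
$$\|\nabla w\|_\infty\le N^\delta\big(N^{-1}\|w\|_\infty+K\big).$$
Compare $w$ with its average over a box of radius $r=N^{1-2\delta}$:
$$\|w\|_\infty\le Cr\|\nabla w\|_\infty+r^{-d/2}\sup_t\|w_t\|_2\le CN^{-\delta}\|w\|_\infty+CN^{1+d\delta}K.$$
Absorb the first term on the right. Since $\delta$ is arbitrary, the lemma follows. ∎

Call a function $Z$ of $\eta$ *tame* if, for $j\le3$, its $j$-th derivative has norm at most $C(1+\|\eta\|_\infty)^C$ as a multilinear form on $\ell^\infty$, uniformly in $N$. Observables and $P_F(u_N(0))$ are tame.

**Lemma 3.** *Let $M$ be admissible and $s=|p|+N\|f\|_\infty\le N^{-1/10}$. On $\mathcal G\times[0,T]$, the solution $\phi=\phi^{M,p,f}$ satisfies*
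$$\|\eta-\nabla\phi^0\|_\infty+N^{-1}\|\phi\|_\infty\le N^{o(1)}(s+N^{-1}).\tag{5}$$
*If $Z$ is tame and even (respectively odd), there is a homogeneous polynomial $\mathcal T$ in $(p,f)$ of degree two (respectively one), depending on $N,M,Z$, such that*
$$\pi_{M,p,f}(Z)-\pi_{M,0,0}(Z)-\mathcal T(p,f)\prec s^3+N^{-\infty}.\tag{6}$$

*Proof.* The difference $w=\phi-\phi^0$ vanishes at time $0$ and solves
$$\partial_tw+\nabla^*\tilde a\nabla w+Mw=-\nabla^*(\tilde ap)+f+(M_0-M)\phi^0.$$
The field $\tilde a$ is close until $\|\eta-\nabla\phi^0\|_\infty$ first reaches $N^{-1/20}$. Up to that time Lemma 2 gives (5). Hence the threshold is not reached before time $T$, and (5) holds throughout.

The difference $w$ solves an ordinary differential equation with a $C^3$ vector field, so it is $C^3$ in $(p,f)$. Let dots denote $\lambda$-derivatives along $(\lambda p,\lambda f)$, $\lambda\in[0,1]$, and put $L=\partial_t+\nabla^*V''(\eta)\nabla+M$. With zero initial data,
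$$L\dot\phi=f-\nabla^*(V''p),\qquad L\ddot\phi=-\nabla^*(V'''\dot\eta^2),\qquad L\dddot\phi=-\nabla^*(3V'''\dot\eta\ddot\eta+V''''\dot\eta^3).$$
By (5), $V''(\eta)$ is close. Applying Lemma 2 three times gives $\|\partial_\lambda^j\eta\|_\infty\le N^{o(1)}s^j$ on $\mathcal G$ for $j=1,2,3$.

Consider the function $(p,f)\mapsto\mathbb E[\mathbf 1_{\mathcal G}Z(\eta_T)]$. It is $C^3$, its third derivative along the ray is $\prec s^3$, and it equals $\pi_{M,p,f}(Z)+N^{-\infty}$. It has the same parity as $Z$, by the symmetry $B\to-B$. Taylor's formula at the origin gives (6). ∎

### 4.3 Proof of Proposition 1

**Lemma 4.** *Let $F$ be an observable and $|p|\le N^{-1/10}$. Then*
$$\bar F(p)-\pi_{M_0,p,0}(F_0)\prec N^{-1}.$$
*For $p=0$ the same holds with $\bar F(0)$ replaced by $\mu_\Lambda(F_0)$, for any finite $\Lambda\supset\Lambda_{8N}$.*

*Proof.* Sample $\phi'$ from $\nu_p$ or $\mu_\Lambda$, independently of $B$. Add a constant so that $\phi'(x_0)=p\cdot x_0$ at one site $x_0$ of the outer boundary of $\Lambda_{3N}$. Run the Langevin dynamics of $H$ in $\Lambda_{3N}$, with noise $B$ and frozen exterior. By the DLR equations this process is stationary.

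Effective resistances in $\Lambda_{3N+1}$ are $O(\log N)$. As in Lemma 1, it follows that $\phi'_t(y)-p\cdot y\prec1$, uniformly for $t\le T$ and $y\in\Lambda_{3N}$.

Write $\phi^p=\phi^{M_0,p,0}$ and $w(t,y)=\phi'_t(y)-p\cdot y-\phi^p_t(y)$. On $[T/2,T]\times\Lambda_{3N}$ we have $w\prec1$ and
$$\partial_tw+\nabla^*\tilde a\nabla w=N^{-2}\phi^p\prec N^{-2}.$$
Estimate (2) with $r=\sqrt N$ gives $\nabla w\prec N^{-\gamma/2}$ on $Q_{2N}(T,0)$. Together with (5), this shows that $\tilde a$ is close there. Proposition 2 with $r=N$ now gives $\nabla w(T,y)\prec N^{-1}$ at the sites on which $F$ depends. Take expectations. ∎

*Proof of Proposition 1.* By Lemmas 3 and 4 there are homogeneous polynomials $\mathcal T_N$ of degree $n_F$ with
$$\bar F(p)-\bar F(0)-\mathcal T_N(p)\prec N^{-1}\qquad\text{for }|p|\le N^{-1/3}.$$
Comparing $N$ with $2N$ on the sphere $|p|=(2N)^{-1/3}$ shows that the coefficients of $\mathcal T_N-\mathcal T_{2N}$ are $\prec N^{-1+n_F/3}$. Thus along powers of two $\mathcal T_N$ converges, at this rate, to a polynomial $P_F$. Choosing $N\asymp|p|^{-3}$ gives the expansion.

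For $F=V'(\nabla_i\phi(0))$, Lemmas 1 and 4 show that $P_F(p)=\bar ap_i$ with one constant $\bar a\in[c_-,c_+]$. For the gradient squared, $\bar F$ is invariant under signed permutations of the coordinates, so $P_F(p)=b_V|p|^2$.

For the virial, integration by parts gives $\pi_{M_0,p,0}\big(\sum_x\phi(x)\partial_x\mathcal H\big)=|\mathbb T|$. By translation invariance this reads
$$\pi_{M_0,p,0}\big(\eta(0)\cdot V'(\eta(0))\big)=1+p\cdot\tau_N(p)+O(N^{-2}\log N).$$
Lemma 4 with $N\asymp|p|^{-3}$ yields $\bar F(p)=1+\bar a|p|^2+o(|p|^2)$. ∎

### 4.4 Proof of Theorem 3

By translation we may take $x=0$. We begin with local equilibrium.

**Lemma 5.** *Let $N\|f\|_\infty\le N^{-1/6}$, $\pi=\pi_{M_1,0,f}$ and $h=\pi(\phi)$. Then $\|\nabla h\|_\infty\prec N^{-1/6}$ and $\|\nabla\nabla h\|_\infty\prec N^{-1}$. For every observable $F$ and every $x\in\mathbb T$,*
$$\pi(F_x)-\bar F(\nabla h(x))\prec N^{-1/2}.$$

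*Proof.* Let $\phi=\phi^{M_1,0,f}$. Estimate (5) gives the first bound, and also $f-M_1\phi\prec N^{-1}$.

Let $M',f'$ be the translates of $M_1,f$ for which $\pi_{M',0,f'}$ has mean $h(\cdot+e_i)$. The difference $w=\phi^{M',0,f'}-\phi$ solves
$$\partial_tw+\nabla^*\tilde a\nabla w+M'w=f'-f-(M'-M_1)\phi=\nabla_i(f-M_1\phi)+M'\nabla_i\phi,$$
and $\tilde a$ is close by (5). The first term on the right has the form $\nabla^*g$ with $g\prec N^{-1}$. The second is $\prec N^{-2}$. Lemma 2 gives $\nabla w\prec N^{-1}$, and taking expectations at time $T$ proves the second bound.

Now put $p=\nabla h(x)$, $\phi^p=\phi^{M_0,p,0}$ and
$$w(t,y)=\phi_t(y)-\phi^p_t(y)-h(x)-p\cdot(y-x).$$
By Lemma 1 and the second bound, $w\prec1$ on $Q_{2\sqrt N}(T,x)$. On this cylinder,
$$\partial_tw+\nabla^*\tilde a\nabla w=f-M_1\phi+N^{-2}\phi^p\prec N^{-1},$$
again with $\tilde a$ close. Proposition 2 with $r=\sqrt N$ gives $\nabla w(T,y)\prec N^{-1/2}$ at bounded distance from $x$. Hence $\pi(F_x)-\pi_{M_0,p,0}(F_x)\prec N^{-1/2}$, and Lemma 4 finishes the proof. ∎

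From now on $F$ is even or odd, $n=n_F$, and $Z=F_0-P_F(u_N(0))$. We set
$$c_N=\pi_{M_1,0,0}(Z),$$
which vanishes if $F$ is odd. The next lemma is the amplification step.

**Lemma 6.** *Let $s=N\|f\|_\infty\le N^{-1/6}$. Assume that $f=0$ on $\Lambda_{2N}$, or that $P_F=0$. Then*
$$\pi_{M_1,0,f}(Z)-c_N\prec s^nN^{-1/6}+N^{-\infty}.$$

*Proof.* Use the notation of Lemma 5 and put $p=\nabla h(0)$. We first show that
$$\pi(Z)-\bar F(0)\prec N^{-1/2}.\tag{7}$$
Lemma 5 and Proposition 1 give $\pi(F_0)-\bar F(0)-P_F(p)\prec N^{-1/2}$. This is (7) if $P_F=0$. Otherwise, (P1) gives $\pi(P_F(u_N))=P_F(\pi(u_N))+O(N^{-d})$. It therefore suffices to prove $\pi(u_N)-p\prec N^{-1/2}$.

Integration by parts gives $\nabla^*\pi(V'(\nabla\phi))=f-M_1h$, which vanishes on $\Lambda_{2N}$. By Lemma 5 and Proposition 1, $\pi(V'(\nabla\phi))-\bar a\nabla h\prec N^{-1/2}$. Hence
$$\Delta h=\nabla^*g\quad\text{on }\Lambda_{2N},\qquad\|g\|_\infty\prec N^{-1/2}.$$

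The function $\rho_1-\rho_{1/2}$ is radial and has integral zero. By Newton's theorem it is the continuum Laplacian of a smooth function $\Psi$ supported in the unit ball. With $\Psi_r=r^{2-d}\Psi(\cdot/r)$, on the lattice we have $\|\rho_r-\rho_{r/2}-\Delta\Psi_r\|_1\le Cr^{-2}$ and $\|\nabla\nabla\Psi_r\|_1\le C$. Summation by parts gives, for $\sqrt N\le r\le N$,
$$|\langle\rho_r-\rho_{r/2},\nabla_ih\rangle|\le C\|g\|_\infty+Cr^{-2}\|\nabla h\|_\infty\prec N^{-1/2}.$$
Sum this over $r=N,N/2,\dots$ down to $r\asymp\sqrt N$. At the last scale, $\langle\rho_r,\nabla_ih\rangle-p_i\prec r/N+1/r$ by Lemma 5. This proves (7).

Apply (7) to $f$ and to $0$, and use (6). We obtain $\mathcal T(0,f)\prec N^{-1/2}$ for every $f$ allowed in the lemma. Rescaling $f$ to size $N^{-1/6}$ and using homogeneity gives
$$\mathcal T(0,f)\prec(sN^{1/6})^nN^{-1/2}\le s^nN^{-1/6}.$$
Since also $s^3\le s^nN^{-1/6}$, a second use of (6) completes the proof. ∎

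Next we remove the boundary condition. For $f$ supported in $\Lambda_{8N}$, let $\pi^\omega_f$ be the measure on $\mathbb R^{\Lambda_{8N}}$ proportional to
$$\exp\big(-H(\phi)-\tfrac12\langle\phi,M_1\phi\rangle+\langle f,\phi\rangle\big),$$
with boundary values $\omega$. Here $f$ may have any size, and we use the same formula as before for $\pi_{M_1,0,f}$.

**Lemma 7.** $|\pi^\omega_f(Z)-\pi_{M_1,0,f}(Z)|\le N^{-\infty}(1+\|\omega\|_\infty+\|f\|_\infty)^C$.

*Proof.* Couple the stationary dynamics for two boundary conditions $\omega,\omega'$ through a common noise. Their difference $v$ solves $\partial_tv+Lv=k$ in $\Lambda_{8N}$. Here $L=\nabla^*\tilde a\nabla+M_1$ has Dirichlet boundary conditions, $k$ is supported on the inner boundary, and $\|k\|_\infty\le C\|\omega-\omega'\|_\infty$.

For a small constant $\kappa>0$, let
$$\vartheta(x)=\exp\big(-\kappa\,\ell^{-1}\min\{(|x|_\infty-4N)_+,N\}\big),\qquad y=\vartheta v.$$
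Since $L$ is symmetric,
$$\langle y,\vartheta L\vartheta^{-1}y\rangle=\sum_{x,x'}L(x,x')\,y(x)\,y(x')\cosh\log\frac{\vartheta(x)}{\vartheta(x')}.$$
When $L(x,x')\ne0$, the hyperbolic cosine equals $1$ unless $x,x'\in S$. It is $1+O(\kappa^2\ell^{-2})$ for neighbours and $1+O(\kappa^2)$ within a block. By (3), for $\kappa$ small enough the sum is at least
$$\langle y,Ly\rangle-C\kappa^2\ell^{-2}\|y\mathbf 1_S\|_2^2\ge cN^{-2}\|y\|_2^2.$$
Thus $\frac d{dt}\|y\|_2\le-cN^{-2}\|y\|_2+\|\vartheta k\|_2$. By stationarity,
$$\|y\|_2\le N^Ce^{-\kappa N/\ell}\|\omega-\omega'\|_\infty=N^{-\infty}\|\omega-\omega'\|_\infty .$$
Note that $y=v$ at the sites on which $Z$ depends.

By strong convexity, the $L^m$ norms of $\|\phi\|_2$ under $\pi^\omega_f$ and $\pi_{M_1,0,f}$ are at most $C_mN^C(1+\|\omega\|_\infty+\|f\|_\infty)$. So the coupling bounds $\pi^\omega_f(Z)-\pi_f^{\omega'}(Z)$. Finally, $\pi_{M_1,0,f}(Z)$ is the average of $\pi^{\omega'}_f(Z)$ over $\omega'$ sampled from $\pi_{M_1,0,f}$. ∎

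The following proposition contains Theorem 3 as the case $f_0=0$, since $\mathbb EZ$ is the mean of the conditional expectation.

**Proposition 3.** *Let $\Lambda\supset\Lambda_{8N}$ be finite and let $d\mu\propto e^{\langle f_0,\phi\rangle}d\mu_\Lambda$. Assume $\|f_0\|_\infty\le KN^{-1-d/2}$ and $\|d\mu/d\mu_\Lambda\|_{L^2(\mu_\Lambda)}\le K$ for a fixed $K$. If $f_0=0$ or $P_F=0$, then for every $m<\infty$*
$$\big\|\mu(Z\mid\mathcal F_N(0))-c_N\big\|_{L^m(\mu)}\prec N^{-nd/2-1/6}.$$

*Proof.* Let $(\xi(x))_{x\in S}$ be independent standard Gaussians, independent of $\phi$. Put $\psi=A(\phi+\ell\xi)$, and let $\psi_*$ be the value of $\psi$ on one fixed block. Given $\phi$, the density of $\psi$ is proportional to $\exp(-\|A\phi-\psi\|_2^2/2\ell^2)$. By Bayes' formula, the law of $\phi-\psi_*$ in $\Lambda_{8N}$, given $\psi$ and $\mathcal F_N(0)$, is $\pi_f^\omega$ with
$$\omega=\phi-\psi_*,\qquad f=f_0\mathbf 1_{\Lambda_{8N}}+\ell^{-2}(\psi-\psi_*\mathbf 1_S).$$
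Since $Z$ depends only on gradients, $\mu(Z\mid\mathcal F_N(0))$ is the conditional expectation of $\pi^\omega_f(Z)$.

Translating one block onto another shows that a difference of two block averages of $\phi$ equals $\langle g,\nabla\phi\rangle$ with $\|g\|_2\le CN\ell^{-d/2}$. A block average of $\ell\xi$ has standard deviation $\ell^{1-d/2}$. Use (P1) under $\mu_\Lambda$, and Cauchy–Schwarz to pass to $\mu$. This shows that every $L^m$ norm of $s=N\|f\|_\infty$ is $\prec N^{-d/2}$, and every $L^m$ norm of $\|\omega\|_\infty$ is $O(N^C)$.

In particular $s\le N^{-1/6}$ outside an event of probability $N^{-\infty}$. If $f_0=0$, then $f$ vanishes on $\Lambda_{2N}$. Lemmas 6 and 7 now give $\|\pi_f^\omega(Z)-c_N\|_{L^m}\prec N^{-nd/2-1/6}$. Conditional expectation is a contraction in $L^m$, so the claim follows. ∎

Combining Theorem 3 with (1) gives
$$\big\|\mathbb E[F_x\mid\mathcal F_N(x)]-\mathbb EF_x\big\|_{L^m}\le CN^{-n_Fd/2}.\tag{8}$$
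By the Markov property, covariances of even observables are therefore $O(|x-y|^{-2d})$ when $x$ and $y$ are at distance at least $|x-y|$ from $\Lambda^c$. By Lemma 4 the same bound holds under $\nu_0$.

### 4.5 Proof of Theorem 1 and Corollary 1

We need the central limit theorem for linear statistics in $U_\varepsilon$. Versions of it are known [23, 19, 22]. For our setting it follows quickly from Proposition 3.

**Lemma 8.** *For $g\in C_c^\infty(U;\mathbb R^d)$, the variable $X_\varepsilon=\varepsilon^{d/2}\sum_xg(\varepsilon x)\cdot\nabla\phi(x)$ converges to $\bar a^{-1/2}\langle\nabla\overline\Gamma,g\rangle$ in law and with all moments.*

*Proof.* Fix $\lambda\in\mathbb R$ and let $d\mu^\lambda\propto e^{\lambda X_\varepsilon}d\mu_{U_\varepsilon}$. By (P1), $X_\varepsilon$ is uniformly sub-Gaussian, so the density of $\mu^\lambda$ is bounded in $L^2$. Also $\lambda X_\varepsilon=\langle f_0,\phi\rangle$ with $\|f_0\|_\infty\le C\varepsilon^{1+d/2}$.

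Put $h=\mu^\lambda(\phi)$. Cauchy–Schwarz and (1) give $|\langle k,\nabla h\rangle|\le C\|k\|_2$ for all $k$. Hence $\|\nabla h\|_2\le C$.

The odd observable $F=V'(\nabla_i\phi(0))-\bar a\nabla_i\phi(0)$ has $P_F=0$. Proposition 3 with $N\asymp1/\varepsilon$ gives
$$\mu^\lambda\big(V'(\nabla\phi(x))\big)=\bar a\nabla h(x)+o(\varepsilon^{d/2}),$$
uniformly for $\varepsilon x$ in compact subsets of $U$. Moreover $\nabla^*\mu^\lambda(V'(\nabla\phi))=f_0$ in $U_\varepsilon$, by integration by parts.

The multilinear interpolations of $\varepsilon^{1-d/2}h(\cdot/\varepsilon)$ are bounded in $H^1(\mathbb R^d)$. Any weak limit $\bar h$ vanishes off $\overline U$, so it lies in $H^1_0(U)$ because $U$ is Lipschitz. By the last two identities it satisfies
$$\bar a\int\nabla\bar h\cdot\nabla\zeta=\lambda\int g\cdot\nabla\zeta\qquad\text{for all }\zeta\in C_c^\infty(U),$$
which determines it. Therefore
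$$\frac d{d\lambda}\log\mathbb Ee^{\lambda X_\varepsilon}=\mu^\lambda(X_\varepsilon)\longrightarrow\int g\cdot\nabla\bar h=\frac\lambda{\bar a}\iint\operatorname{div}g(x)\,G_U(x,y)\operatorname{div}g(y)\,dx\,dy .$$
The left side is bounded locally uniformly in $\lambda$. Integrating in $\lambda$ gives convergence of the Laplace transforms. ∎

*Proof of Theorem 1.* Choose $\theta>0$ so that the cubes of radius $10\theta$ around the points $x^{(j)}$ are disjoint and lie in $U$. Let $N=\lfloor\theta/\varepsilon\rfloor$ and
$$X_j=\Phi^{F^j}_\varepsilon(x_\varepsilon^{(j)}),\qquad Y_j=P_{F^j}\big(u_N(x_\varepsilon^{(j)})\big)-\mathbb EP_{F^j}\big(u_N(x_\varepsilon^{(j)})\big).$$
By the Markov property,
$$\mathbb E\prod_jX_j=\mathbb E\prod_j\mathbb E\big[X_j\mid\mathcal F_N(x_\varepsilon^{(j)})\big],$$
and likewise for the $Y_j$. Replace the factors one at a time. Theorem 3, (1), (8) and Hölder's inequality give
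$$\Big|\mathbb E\prod_jX_j-\mathbb E\prod_jY_j\Big|\le CN^{-nd/2-1/7}.$$

By Lemma 8 and (1), the vectors $\varepsilon^{-d/2}u_N(x^{(j)}_\varepsilon)$ converge jointly, with all moments, to the Gaussian vectors $\bar a^{-1/2}\langle\nabla\overline\Gamma,\rho_\theta(\cdot-x^{(j)})\rangle$. The Green's function is harmonic in each variable off the diagonal, and $\rho$ is radial. By the mean value property, the covariances between different indices $j\ne j'$ are therefore $\bar a^{-1}\partial_i^{(1)}\partial_{i'}^{(2)}G_U(x^{(j)},x^{(j')})$.

A centered homogeneous polynomial of degree one or two in Gaussian variables equals its Wick ordering. The diagram formula [21, Theorem 3.12] gives the result. ∎

*Proof of Corollary 1.* Each point carries two legs, so a diagram without self-contractions is a union of loops of length at least two. The loops partition $[k]$. Each full cycle on a block $B$ accounts for $2^{|B|-1}$ diagrams, as in the proof of [11, Theorem 1]. The $k$ vertices and $k$ propagators contribute the factor $(b/\bar a)^k$. ∎

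### 4.6 Proof of Theorem 2

**Tightness.** Let $f_\varepsilon(x)$ be the average of $f$ over $\varepsilon x+[0,\varepsilon)^d$. Then
$$\varepsilon^{-d/2}\langle\Phi^F_\varepsilon,f\rangle=\varepsilon^{d/2}\sum_{x\in U_\varepsilon}f_\varepsilon(x)\Phi_\varepsilon^F(x).$$
By (1), its $L^m$ norm is at most $C_m$ times the $L^2$ norm of $f$ on the $\sqrt d\,\varepsilon$-neighbourhood of $U$. The fields are supported in a fixed compact set, so (P4) gives tightness in $\mathcal C^\alpha(\mathbb R^d)$.

**Finite-dimensional distributions.** By the same bound, density and linearity, it suffices to treat a single $f\in C_c^\infty(U)$. Write
$$\varepsilon^{-d/2}\langle\Phi^F_\varepsilon,f\rangle=X+L,$$
where $X$ comes from $\tilde F$ and $L$ from $v_F\cdot\nabla\phi(0)$.

*The variance.* The odd part of $\tilde F$ has zero polynomial. Apply Theorem 3 to the odd part and (8) to the even part:
$$\big\|\mathbb E[\Phi_\varepsilon^{\tilde F}(x)\mid\mathcal F_N(x)]\big\|_{L^2}\le CN^{-d/2-1/7}.\tag{9}$$
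By the Markov property, for $\varepsilon x,\varepsilon y$ in a compact subset of $U$,
$$|\operatorname{Cov}(\tilde F_x,\tilde F_y)|\le C(1+|x-y|)^{-d-2/7}.\tag{10}$$
Lemma 4, applied to $\tilde F_0$ and $\tilde F_0\tilde F_z$, shows that $\operatorname{Cov}(\tilde F_x,\tilde F_{x+z})\to\operatorname{Cov}_{\nu_0}(\tilde F_0,\tilde F_z)$, uniformly for such $x$. Hence the series $\chi_F$ converges absolutely. By dominated convergence, $\mathbb EX^2\to\chi_F\|f\|_{L^2}^2$.

*Gaussianity.* We use Bernstein's block method. Let $R=\lfloor\varepsilon^{-1/2}\rfloor$ and $r=R^{1-1/(8d)}$. The *walls* are the sites with a coordinate in $R\mathbb Z$, and $\mathcal W$ is the $\sigma$-field generated by $\phi$ on the walls. Given $\mathcal W$, the fields in the different cells $Q$ between the walls are independent.

Let $X_Q$ be the part of $X$ coming from sites of $Q$ at $\ell^\infty$-distance more than $r$ from the walls. At most $C(\varepsilon R)^{-d}$ of the $X_Q$ are non-zero. Since $r/R\to0$, (1) gives $X-\sum_QX_Q\to0$ in $L^2$.

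Put $m_Q=\mathbb E[X_Q\mid\mathcal W]$. By (9),
$$\sum_Q\mathbb Em_Q^2\le CR^dr^{-d-2/7}\to0.$$
For $Q\ne Q'$ we have $\mathbb E[m_Qm_{Q'}]=\mathbb E[X_QX_{Q'}]$. By (10), these terms sum in absolute value to $O(r^{-2/7})$. Consequently $\sum_Qm_Q\to0$ in $L^2$, and $\sum_Q\mathbb EX_Q^2\to\chi_F\|f\|_{L^2}^2$.

The $X_Q$ depend on disjoint sets of gradients. So (P1) and (1) give
$$\operatorname{Var}\Big(\sum_QX_Q^2\Big)\le C\sum_Q\mathbb E\big[X_Q^2\|DX_Q\|_2^2\big]\le C(\varepsilon R)^d,\qquad\sum_Q\mathbb EX_Q^4\le C(\varepsilon R)^d.$$
It follows that $\sum_Q\operatorname{Var}(X_Q\mid\mathcal W)\to\chi_F\|f\|_{L^2}^2$ in probability, and that Lyapunov's condition holds conditionally on $\mathcal W$. Hence
$$\mathbb E[e^{i\lambda X}\mid\mathcal W]\to\exp\big(-\tfrac12\lambda^2\chi_F\|f\|_{L^2}^2\big)\quad\text{in probability}.$$

*Independence.* Summation by parts gives $L=\langle k,\phi\rangle$ with $\|k\|_2\le C\varepsilon$. By (P1) and Poincaré's inequality in the cells, $\operatorname{Var}(L\mid\mathcal W)\le CR^2\varepsilon^2\to0$. Thus $L$ is within $o(1)$ in $L^2$ of a $\mathcal W$-measurable variable, and $X$ and $L$ are asymptotically independent. Lemma 8 identifies the limit of $L$.

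**Positivity of $\chi_F$.** Let $F$ be the gradient squared or the virial. Both are even, so $v_F=0$. Since $\chi_F$ does not depend on $U$, take $U$ to be a unit cube, and put
$$\Sigma=\sum_{x\in U_\varepsilon}F_x,\qquad Y=\sum_{x\in U_\varepsilon}\phi(x)\,\partial_xH-|U_\varepsilon|=\sum_e\nabla\phi(e)\,V'(\nabla\phi(e))-|U_\varepsilon| .$$
Here $e$ ranges over the edges meeting $U_\varepsilon$. The variance computation above and (1) give $\varepsilon^d\operatorname{Var}\Sigma\to\chi_F$. By (P1), $\operatorname{Var}Y\le C\varepsilon^{-d}$.

Integration by parts gives $\mathbb EY=0$, whence $c_+\sum_e\mathbb E(\nabla\phi(e))^2\ge|U_\varepsilon|$. It also gives
$$\mathbb E[\Sigma Y]=\mathbb E\sum_{x}\phi(x)\,\partial_x\Sigma\ \ge\ c\sum_{x\in U_\varepsilon}\mathbb E|\nabla\phi(x)|^2\ \ge\ c'\varepsilon^{-d},$$
because boundary edges contribute only $O(\varepsilon^{1-d})$. By Cauchy–Schwarz, $\operatorname{Var}\Sigma\ge c''\varepsilon^{-d}$. Hence $\chi_F>0$. ∎

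## 5 Discussion and open questions

The two limit theorems of [11] do not depend on Gaussianity. Under (V), the potential enters the limits only through $\bar a$, the Taylor polynomials $P_F$ and the susceptibilities $\chi_F$.

We have not shown that $b_V\ne0$ for every $V$. It equals $1$ for quadratic potentials. If it vanishes for some $V$, Corollary 1 says that the correlations of the gradient squared are $o(\varepsilon^{dk})$ for that potential. The correlation limit for the virial and both white noise limits are non-degenerate for every $V$ satisfying (V).

We do not expect the exponent $1/7$ in Theorem 3 to be optimal. It would also be interesting to treat non-zero slopes, where the symmetry $\phi\to-\phi$ is lost, and the non-convex potentials of [10].

## A Appendix: proof of Proposition 2

We first bound the effect of a source term.

**Lemma A.1.** *Let $\tilde a$ be any coefficient field. Let $v$ solve $\partial_tv+\nabla^*\tilde a\nabla v=\nabla^*g+f$ on $\mathbb T$ during a time interval of length $r^2$, with zero initial data. Then*
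$$\|v\|_\infty\le Cr\sqrt{\log N}\,\|g\|_\infty+r^2\|f\|_\infty .$$

*Proof.* Fix $(t,x)$. For $s\le t$, let $k_s$ solve $\partial_sk=\nabla^*\tilde a\nabla k$ with $k_t=\delta_x$. Each $k_s$ is a probability vector, and
$$v(t,x)=\int\big(\langle\nabla k_s,g_s\rangle+\langle k_s,f_s\rangle\big)\,ds .$$
The inequality $(y-z)^2\le\frac{y+z}2(y-z)(\log y-\log z)$ for $y,z>0$, together with Cauchy–Schwarz, gives
$$\|\nabla k_s\|_1^2\le C\langle\nabla\log k_s,\tilde a\nabla k_s\rangle=C\frac d{ds}\sum_yk_s(y)\log k_s(y).$$
The last sum lies in $[-\log|\mathbb T|,0]$. Hence $\int\|\nabla k_s\|_1\,ds\le Cr\sqrt{\log N}$. ∎

Fix $\beta\in(0,1/10)$ and put $q=N^{-\beta}$.

**Step 1: approximate correctors.** Let $\hat\phi^i=\hat\phi^{M_0,qe_i,0}$ and define
$$\Xi^i=\frac{\hat\phi^i-\phi^0}q,\qquad J^i=\frac{V'(qe_i+\nabla\hat\phi^i)-V'(\nabla\phi^0)}q=a^i(e_i+\nabla\Xi^i).$$
Here $a^i$ is a coefficient field with $|a^i-a|\le Cq|e_i+\nabla\Xi^i|$. Subtracting the two dynamics gives
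$$\partial_t\Xi^i+\nabla^*J^i=-N^{-2}\Xi^i.\tag{11}$$

By Lemma 1, $\Xi^i\prec q^{-1}$. Apply (2) with $r=q^{-1}$ to the locally defined function $x_i+\Xi^i$. This gives $e_i+\nabla\Xi^i\prec q^{\gamma-1}$, and so $a^i-a\prec q^\gamma$. Together with the flux bound of Lemma 1, we find that with probability $1-N^{-\infty}$ the following hold for $|t|\le3T$:

1. $|\Xi^i|\le q^{-2}$.
2. $|a^i-a|\le1/\log N$.
3. The average of $J^i$ over any cube of side $\lceil q^{-2}\rceil$ is within $1/\log N$ of $\mathsf a(N,q)e_i$.

On this event, Caccioppoli's inequality shows that $e_i+\nabla\Xi^i$ and $J^i$ have bounded quadratic mean on the cylinders of radius $r\in[q^{-3},N]$ used below.

**Step 2: decay of oscillation for the backward equation.** Let $\hat Q_r=[t,t+r^2)\times\Lambda_r(x)$, with $|t|\le2T$ and $q^{-3}\le r\le N$. We claim that there is $\theta\in(0,1/2)$, depending only on $\beta,d,c_\pm$, with the following property for large $N$ on the event of Step 1. If $\tilde a$ is close on $\hat Q_r$ and $-\partial_tw+\nabla^*\tilde a\nabla w=0$ there, then
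$$\operatorname{osc}_{\hat Q_{\theta r}}w\le\theta^{1-\beta}\operatorname{osc}_{\hat Q_r}w.\tag{12}$$

To choose $\theta$, consider continuum solutions $0\le\bar w\le1$ of $\partial_t\bar w+\mathsf a\Delta\bar w=0$ in $(0,1)\times(-1,1)^d$, with $\mathsf a\in[c_-,c_+]$. Their oscillation on $(0,\theta^2)\times(-\theta,\theta)^d$ is at most $C_1\theta$. Fix $\theta$ with $C_1\theta<\theta^{1-\beta}$.

Suppose (12) fails along a sequence $N\to\infty$, with $w$ normalized to have range $[0,1]$. Translate the cylinders to the origin and rescale them by $r$. By (P2), along a subsequence $w$ converges uniformly on compact subsets of $[0,1)\times(-1,1)^d$ to a continuous function $\bar w$. We may also assume $\mathsf a(N,q)\to\mathsf a$. It suffices to show that $\partial_t\bar w+\mathsf a\Delta\bar w=0$, as this contradicts the choice of $\theta$.

Let $\bar\zeta\in C_c^\infty((0,1)\times(-1,1)^d)$ and $\zeta(t,x)=\bar\zeta(t/r^2,x/r)$. Test the equation for $w$ with
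$$\Theta=\zeta+\sum_i\Xi^i\,\nabla_i\zeta .$$
This gives
$$\int\big(\langle w,\partial_t\Theta\rangle+\langle\nabla w,\tilde a\nabla\Theta\rangle\big)\,dt=0 .$$
We have $|\Xi^i|/r\le q\to0$ and $|\tilde a-a^i|\le2/\log N$. Using (11), we get
$$\tilde a\nabla\Theta=\sum_iJ^i\,\nabla_i\zeta+o(r^{-1}),\qquad\partial_t\Theta=\partial_t\zeta-\sum_i(\nabla_i\zeta)\,\nabla^*J^i+o(r^{-2}),$$
with errors measured in quadratic mean.

By Caccioppoli's inequality, $\nabla w$ has quadratic mean $O(r^{-1})$ near the support of $\zeta$. The errors therefore contribute $o(r^d)$. After a summation by parts, the two terms containing $\nabla w\cdot J^i\,\nabla_i\zeta$ cancel, and we are left with
$$\int\sum_x\Big(w(x)\,\partial_t\zeta(x)-\sum_{i,j}w(x+e_j)\,J^i_j(x)\,\nabla_j\nabla_i\zeta(x)\Big)\,dt=o(r^d).$$
The rescaled $J^i$ are bounded in $L^2$. By property 3 and $q^{-2}=o(r)$, they converge weakly to $\mathsf ae_i$. Dividing by $r^d$ gives $\iint\bar w\,(\partial_t\bar\zeta-\mathsf a\Delta\bar\zeta)=0$. This proves (12).

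**Step 3: time reversal.** The increments of $B$ can be recovered from the path $\phi^0$. So the event of Step 1 is a condition on that path. By reversibility, $t\mapsto\phi^0_{-t}$ satisfies the same condition with probability $1-N^{-\infty}$. When it does, (12) holds for the forward equation on the cylinders $Q_r(t,x)$.

**Step 4: iteration.** Let $w$ be as in Proposition 2, and put
$$K=\|g\|_\infty+r\|f\|_\infty,\qquad\Omega(r')=\operatorname{osc}_{Q_{r'}(t,x)}w .$$
For $N^{3\beta}\le r'\le r$, subtract from $w$ the solution of Lemma A.1 with the sources restricted to $Q_{r'}(t,x)$. The remainder solves the homogeneous equation there, so Step 3 gives
$$\Omega(\theta r')\le\theta^{1-\beta}\Omega(r')+Cr'K\log N.$$
Iterate until $r'=\theta^jr$ first falls below $N^{3\beta}$. Then $r'\ge1$ and
$$\Omega(r')/r'\le C_\beta N^\beta\big(\Omega(r)/r+K\log^2N\big).$$
Since $|\nabla_iw(t,x)|\le\Omega(r')$, this proves the estimate of Proposition 2 with $N^{5\beta}$ in place of $N^{o(1)}$, for large $N$.

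Finally let $\beta=\beta_N\to0$ slowly. Intersect the resulting event with the event of Lemma 1 for $\phi^0$, and with the images of both under $\phi^0\to-\phi^0$. This defines $\mathcal G$. ∎

## References

[1] D. Adame-Carrillo, D. Behzad, K. Kytölä. Fock space of local fields of the discrete GFF and its scaling limit bosonic CFT. arXiv:2404.15490.

[2] S. Aida, D. Stroock. Moment estimates derived from Poincaré and logarithmic Sobolev inequalities. *Math. Res. Lett.* 1 (1994).

[3] S. Andres, A. Chiarini, M. Slowik. Quenched local limit theorem for random walks among time-dependent ergodic degenerate weights. *Probab. Theory Related Fields* 179 (2021).

[4] S. Armstrong, P. Dario. Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models. arXiv:2203.14926.

[5] S. Armstrong, S. Ferguson, T. Kuusi. Higher-order linearization and regularity in nonlinear homogenization. *Arch. Ration. Mech. Anal.* 237 (2020).

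[6] S. Armstrong, W. Wu. $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model. *Comm. Pure Appl. Math.* 75 (2022).

[7] M. Avellaneda, F.-H. Lin. Compactness methods in the theory of homogenization. *Comm. Pure Appl. Math.* 40 (1987).

[8] D. Bakry, M. Émery. Diffusions hypercontractives. *Séminaire de Probabilités XIX*, Springer, 1985.

[9] H. Brascamp, E. Lieb. On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.* 22 (1976).

[10] S. Buchholz, C. Cotar, F. Schweiger. Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian Free Field. arXiv:2608.14526.

[11] A. Cipriani, R. S. Hazra, A. Rapoport, W. M. Ruszel. Properties of the gradient squared of the discrete Gaussian free field. arXiv:2207.09401.

[12] J.-M. Combes, L. Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators. *Comm. Math. Phys.* 34 (1973).

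[13] F. Coppini, W. M. Ruszel. Central limit theorems for non-linear functionals of Gaussian fields via Wiener chaos decomposition. arXiv:2512.13148.

[14] F. Coppini, W. M. Ruszel. Gaussian fluctuations of differential observables of stationary lattice fields. arXiv:2610.04452.

[15] T. Delmotte, J.-D. Deuschel. On estimating the derivatives of symmetric diffusions in stationary random environment, with applications to $\nabla\phi$ interface model. *Probab. Theory Related Fields* 133 (2005).

[16] T. Funaki, H. Spohn. Motion by mean curvature from the Ginzburg–Landau $\nabla\phi$ interface model. *Comm. Math. Phys.* 185 (1997).

[17] M. Furlan, J.-C. Mourrat. A tightness criterion for random fields, with application to the Ising model. *Electron. J. Probab.* 22 (2017).

[18] K. Gawędzki, A. Kupiainen. Lattice dipole gas and $(\nabla\varphi)^4$ models at long distances: decay of correlations and scaling limit. *Comm. Math. Phys.* 92 (1984).

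[19] G. Giacomin, S. Olla, H. Spohn. Equilibrium fluctuations for $\nabla\varphi$ interface model. *Ann. Probab.* 29 (2001).

[20] S. Hilger. Decay of covariance for gradient models with non-convex potential. arXiv:2007.10869.

[21] S. Janson. *Gaussian Hilbert Spaces*. Cambridge University Press, 1997.

[22] J. Miller. Fluctuations for the Ginzburg–Landau $\nabla\phi$ interface model on a bounded domain. *Comm. Math. Phys.* 308 (2011).

[23] A. Naddaf, T. Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. *Comm. Math. Phys.* 183 (1997).

[24] J. Nash. Continuity of solutions of parabolic and elliptic equations. *Amer. J. Math.* 80 (1958).

[25] H. Shen. A renormalization group method by harmonic extensions and the classical dipole gas. arXiv:1311.2305.
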